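\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Curvature and bilinear multipliers in the local $L^2$ range]
{On curvature and the bilinear multiplier problem in the local $L^2$ range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the bilinear Fourier multiplier given by the characteristic function
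of a domain in $\R^{2d}$. For $d\ge3$, one boundary point with definite second
fundamental form makes it unbounded throughout the open Banach triangle,
including the local $L^2$ range. For $d=2$ this is false. We prove local $L^2$
bounds for a class of curved boundaries, and obtain a convex domain with a
positively curved piece of boundary whose multiplier is bounded exactly in the
open local $L^2$ range.
\end{abstract}
\maketitle

\section{Introduction}

Fefferman \cite{fefferman} proved that for $d\ge2$ the characteristic function
of a ball is an $L^p(\R^d)$ multiplier only when $p=2$. One boundary point with
a nonzero principal curvature is enough for his argument. We ask how much of
this remains true for bilinear multipliers.

As in \cite{gautam}, we work with trilinear forms. Let
\[
\Gamma=\{\vec\xi=(\xi_1,\xi_2,\xi_3)\in(\R^d)^3:\ \xi_1+\xi_2+\xi_3=0\},
\]
and for a bounded function $m$ on $\Gamma$ put
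\[
\Lambda_m(f_1,f_2,f_3)=\int_\Gamma m(\vec\xi\,)\,
\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3)\,d\xi_1\,d\xi_2 .
\]
For a domain $D\subset\Gamma$ we write $\Lambda_D$ for $\Lambda_{\chi_D}$.
Throughout, $\vec p=(p_1,p_2,p_3)$ satisfies $1<p_j<\infty$ and
$\sum 1/p_j=1$. The form is \emph{of type $\vec p$} if
$|\Lambda_m(f_1,f_2,f_3)|\le C\prod\|f_j\|_{p_j}$ for Schwartz functions.
Equivalently, the bilinear multiplier maps $L^{p_1}\times L^{p_2}$ to
$L^{p_3'}$. The \emph{local $L^2$ range} consists of the triples with all
$p_j\ge2$. A \emph{$j$-th coordinate slice} is a subset of $\Gamma$ on which
$\xi_j$ takes a prescribed value.

For $d\ge2$, unboundedness outside the local $L^2$ range was proved for the ball
by Diestel and Grafakos \cite{dg}, and for smooth strictly convex compact sets
by Grafakos and Reguera \cite{gr}. Gautam \cite{gautam} found a local
hypothesis: if $d=2$ and a $j$-th coordinate slice cuts a smooth piece of
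$\partial D$ in a curve of nonzero curvature, then $\Lambda_D$ is not of type
$\vec p$ when $p_i<2$ for some $i\ne j$. He deduced that local strict convexity
excludes every triple outside the local $L^2$ range, in all dimensions $d\ge2$,
and he left that range open. Recently Grafakos and Li \cite{gl} proved that the
ball is unbounded for all exponents when $d\ge2$. They also treat domains with
suitable families of tangent half-spaces, among them convex domains with
reflection symmetries. In the positive direction, a generic half-space for $d=2$
gives the triangular Hilbert transform. It was shown to be of type $(3,3,3)$ in
\cite{openai}, and of every type $\vec p$ by Li, Liu, Wang and Wu \cite{llww}.

These results suggest that local strict convexity should by itself exclude all
exponents. We show that this is true for $d\ge3$ and false for $d=2$. A boundary
point is called \emph{smooth} if near it $D=\{\rho>0\}$, with $\rho$ smooth and
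$d\rho\neq0$.

\begin{maintheorem}
\textup{(a)} Let $d\ge3$. Suppose that, at some smooth boundary point of $D$, a
$j$-th coordinate slice meets $\partial D$ transversally in a hypersurface of
the slice with at least two nonzero principal curvatures. Then $\Lambda_D$ is
not of type $\vec p$, unless $p_i=2$ for some $i\ne j$.

\textup{(b)} Let $d=2$, and let $\gamma_1,\gamma_2,\gamma_3$ be smooth plane
curves such that $\gamma_j(0)=0$ and the vectors $\gamma_j'(0)$ are pairwise
linearly independent. Consider, near the origin of $\Gamma$, the translation
hypersurface
\[
\Sigma=\big\{\big(\gamma_2(x_2)-\gamma_3(x_3),\ \gamma_3(x_3)-\gamma_1(x_1),\
\gamma_1(x_1)-\gamma_2(x_2)\big)\big\}.
\]
For small $r>0$, let $D$ be the part of the box $\{\xi_1,\xi_2\in(-r,r)^2\}$ on
one side of $\Sigma$. Then $\Lambda_D$ is of type $\vec p$ whenever
$p_1,p_2,p_3>2$. If all three curves have nonzero curvature at $0$, it is of no
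other type.
\end{maintheorem}

The exception in (a) is necessary, as $D=\{|\xi_i|<1\}$ shows. The number of
curvatures cannot be reduced to one, as a cylinder over a domain from (b) shows.
In (b), the $j$-th slices of $\Sigma$ are copies of $\pm\gamma_j$. Thus no point
of the open local $L^2$ range can be added to Gautam's theorem, even if all
three slices are curved.

\begin{corollary}\label{convex}
\textup{(a)} If $d\ge3$ and $\partial D$ has definite second fundamental form at
one smooth point, then $\Lambda_D$ is not of type $\vec p$ for any $\vec p$.
This applies to every bounded domain with smooth boundary.

\textup{(b)} If $d=2$, there is a bounded convex domain $D$, whose boundary has
definite second fundamental form on an open piece, such that $\Lambda_D$ is of
type $\vec p$ if and only if $p_1,p_2,p_3>2$.
\end{corollary}

A normal vector $\vec v=(v_1,v_2,v_3)\in\Gamma$ determines a triangle in $\R^d$
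with vertices $v_j$. We call $\vec v$ \emph{nondegenerate} if these vertices are
not collinear. Near a point with such a normal, every bounded example comes from
the plane, apart from the exponent $2$.

\begin{theorem}\label{cylinder}
Let $\Lambda_D$ be of type $\vec p$, where no $p_j$ equals $2$. Suppose that the
normal at a smooth boundary point is nondegenerate, and let $P\subset\R^d$ be
the plane spanned by its triangle. Then near that point $\chi_D$ depends only on
the orthogonal projections of $\xi_1,\xi_2,\xi_3$ to $P$.
\end{theorem}

For $d=2$ we also find new obstructions. At a point with nondegenerate normal,
the tangents $X_1,X_2,X_3$ of the three slice curves form a basis of the tangent
space. Let $(\kappa_{jk})$ be the matrix of the second fundamental form in this
basis. Gautam's hypothesis is $\kappa_{jj}\ne0$. The other entries act as
follows.

\begin{theorem}\label{mixed}
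Let $d=2$ and $\{i,j,k\}=\{1,2,3\}$, and consider a smooth boundary point of $D$
with nondegenerate normal.

\textup{(a)} If $\kappa_{ji}\kappa_{jk}\ne0$, then $\Lambda_D$ is not of type
$\vec p$ when $p_j\le2$.

\textup{(b)} If $\kappa_{jk}\neq0$, then $\Lambda_D$ is not of type $\vec p$
when $1/p_j-1/p_i\ge1/2$.
\end{theorem}

Together with Gautam's theorem, this shows that at a point with nondegenerate
normal \emph{any} nonzero second fundamental form excludes an open set of
exponents. Part (b) applies to the domain $\{\xi_{2,2}+\xi_{1,1}\xi_{3,1}>0\}$,
where $\xi_{j,m}$ is the $m$-th coordinate of $\xi_j$. This is the example with
flat slices that was left untreated in \cite{gautam}; it has $\kappa_{13}\ne0$
wherever $\xi_{1,1}\neq\xi_{3,1}$.

The negative results use Fefferman's method, with one function held fixed along
a slice as in \cite{gautam}. The new observation for $d\ge3$ is that, when the
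plane of the triangle turns along a slice, a suitable projection flattens the
triangles into segments pointing in many directions. No special normals or
symmetries are then needed.

The positive result builds on the method of \cite{openai}. We take from that
paper the cyclic trace with Gaussian windows, the energy of the two operators
meeting at a vertex and its comparison with single-operator energies, and the
organization of the trace by its largest singular value. Cyclic traces appeared
earlier in \cite{ktz}, and telescoping energies in \cite{kovac,durcik};
resolvents are used in \cite{llww}. In the flat case the centers of the three
windows move independently, which makes a dangerous mixed derivative disappear.
For curved $\gamma_j$ they cannot. We cancel that derivative by running the heat
flow with respect to an \emph{indefinite} quadratic form. The resulting terms of
the wrong sign are absorbed by adjoining modulated copies of the operators. Our
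energy is a logarithmic determinant. The proof is self-contained and uses no
estimate for the triangular Hilbert transform. We do not classify all boundaries
for $d=2$; see Section~\ref{open}.

\section{Notations and preliminaries}\label{prelim}

We write $\hat f(\xi)=\int f(x)e^{-\ii x\cdot\xi}dx$ and
$\jap x=(1+|x|^2)^{1/2}$. The notation $A\lesssim B$ means $A\le CB$, also for
self-adjoint operators. The norm of $\Lambda_m$ is unchanged by translations and
dilations of $m$. Type $\vec p$ is preserved when $m$ is multiplied by a function
with integrable Fourier transform; for $d=2$ this includes all of
$C^4_c(\Gamma)$. It is also preserved under multiplication by $\chi_Q(\xi_j)$
for a cube $Q$.

\subsection{Slices}
Let $\vec v$ be normal to $\partial D$ and let $\{i,j,k\}=\{1,2,3\}$. Use
$\xi_i$ as the coordinate on a $j$-th slice. The slice is transversal to
$\partial D$ exactly when $v_i\ne v_k$, and then the intersection has normal
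$v_i-v_k$.

If $\vec v$ is nondegenerate, the tangent spaces of the three intersections span
the tangent space of $\partial D$. Indeed, if $\vec w\in\Gamma$ is orthogonal to
all three, then each side of its triangle is a multiple of the corresponding
side for $\vec v$. The sides sum to zero, so the three multiples agree and
$\vec w\in\R\vec v$.

\subsection{Besicovitch sets}
We use a variant of the construction in \cite{keich}, weighted so that the
strips separate on both sides of the region where they overlap.

\begin{lemma}\label{strips}
For each $N\ge1$ there are strips $S_\omega\subset\R^2$, $\omega\in\{0,1\}^N$,
with slopes $\theta_\omega\in[0,1]$, that are pairwise disjoint in
$\{x\le-1\}\cup\{x\ge2\}$. Each set $R_\omega=S_\omega\cap\{0\le x\le1\}$ has
area $2^{-N-1}$, and $K=\bigcup R_\omega$ has area at most $5/N$.
\end{lemma}

\begin{proof}
Put
\[
c_n(x)=\frac{Nx-n}{N+n},\qquad
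\ell_\omega=\sum_{n=1}^N\omega_n2^{-n}c_n,\qquad
S_\omega=\{|y-\ell_\omega(x)|<2^{-N-2}\}.
\]
If $x\le-1$ or $x\ge2$, then $|c_n(x)|$ is nonincreasing in $n$ and is at least
$1/2$. Looking at the first place where $\omega$ and $\omega'$ differ gives
$|\ell_\omega(x)-\ell_{\omega'}(x)|\ge2^{-N-1}$.

If $(m-1)/N\le x\le m/N$, then $\sum_{n\ge m}2^{-n}|c_n(x)|\le2^{2-m}/N$. So the
section of $K$ at $x$ is covered by $2^{m-1}$ intervals of length
$2^{3-m}/N+2^{-N-1}$. Integrating in $x$ gives $|K|\le5/N$.
\end{proof}

\subsection{Coordinates near a translation hypersurface}\label{coords}
In part (b) of the Main Theorem, rescale the three parameters so that the
vectors $e_j=\gamma_j'(0)$ sum to zero. Replacing $\gamma_j(x)$ by
$\eps^{-1}\gamma_j(\eps x)$ only dilates $\Sigma$. We may therefore assume that
the curves are defined on $I=[-1,1]$ and that
\begin{equation}\label{quotient}
\bar\gamma_j(x,y):=\frac{\gamma_j(x)-\gamma_j(y)}{x-y}=e_j+O(\eps)
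\quad\text{in every }C^L(I^2).
\end{equation}
Here $\eps$ is small; its final choice is made in Proposition~\ref{bessel}. The
formulas
\begin{equation}\label{xy}
\xi_k=\gamma_i(x_i)-\gamma_j(y_j),\qquad(i,j,k)\text{ a cyclic permutation of }(1,2,3),
\end{equation}
define coordinates $(x,y)\in I^6$ on a neighborhood of $0$ in $(\R^2)^3$. With
$a_j=y_j-x_j$ we have $\sum\xi_j=-\sum a_j\bar\gamma_j(x_j,y_j)$. Hence
\begin{equation}\label{aj}
a_j=\alpha_ja_1\quad\text{on }\Gamma,\qquad\text{with smooth }\alpha_j=1+O(\eps).
\end{equation}
The pair $(\xi_2,\xi_3)$ gives coordinates on $\Gamma$, and therefore so does
$(x_3,y_1,x_1,y_2)$ near $0$. Thus $\Sigma=\{a_1=0\}$ is a smooth hypersurface,
and its two sides are $\{\pm a_1>0\}$.

\section{Square function estimates}

The following is a positive form of \cite[Lemma 3.1(b)]{gautam}, which in turn
adapts the lemma of Meyer in \cite{fefferman}.

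\begin{lemma}\label{meyer}
Let $\Lambda_D$ be of type $\vec p$. Let $\vec\xi^{\,n}$ be finitely many smooth
boundary points in one third coordinate slice, with repetitions allowed. Let
$\vec v^{\,n}$ be inner normals there, of any lengths, with $v_1^n\ne v_2^n$.
Let $L:\R^d\to\R^2$ be a linear surjection and put $u_i^n=L(v_i^n-v_3^n)$. Then
\begin{multline}\label{square}
\sum_n\int_0^1\!\!\int_{\R^2}f_1^n(z+tu_1^n)\,f_2^n(z+tu_2^n)\,h(z)\,dz\,dt\\
\le C\|h\|_{p_3}\prod_{i=1}^2\Big\|\Big(\sum_n|f_i^n|^2\Big)^{1/2}\Big\|_{p_i}
\end{multline}
for nonnegative bounded functions of compact support. The constant depends only
on $D$ and $\vec p$.
\end{lemma}

\begin{proof}
First take Schwartz functions on $\R^d$. Choose
$\vec b^{\,n}=(b^n,-b^n,0)$ with $\vec b^{\,n}\cdot\vec v^{\,n}=1$. For
$\tau\in\R$ and $r>0$ put
$m_n(\vec\eta\,)=\chi_{rD}(r\vec\xi^{\,n}+\tau\vec b^{\,n}+\vec\eta\,)$. Then
$\Lambda_{m_n}(f_1^n,f_2^n,h)=\Lambda_{rD}(F_1^n,F_2^n,H)$, where capital
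letters denote modulations of the original functions, and $H$ does not depend on
$n$. With independent random signs $\sigma_n$,
\[
\sum_n\Lambda_{m_n}(f_1^n,f_2^n,h)
=\mathbb E\,\Lambda_{rD}\Big(\sum_n\sigma_nF_1^n,\sum_n\sigma_nF_2^n,H\Big).
\]
By the inequalities of H\"older and Khintchine, this is bounded by the right
side of \eqref{square}. Letting $r\to\infty$ gives the same bound for the
half-spaces $\{\vec\eta\cdot\vec v^{\,n}+\tau>0\}$.

Choose $\phi\in C_c^\infty(\R)$ with $\phi\ge\chi_{[0,1]}$, and let
$\Phi(y)=\int\phi(t)e^{\ii ty}dt$. Integrating the half-space symbols against
$\Phi'(-\tau)\,d\tau$ gives the symbols $\Phi(\vec\eta\cdot\vec v^{\,n})$. The
corresponding forms are, up to a fixed constant,
\[
\iint\phi(t)f_1^n(x+tv_1^n)f_2^n(x+tv_2^n)h(x+tv_3^n)\,dx\,dt .
\]
By positivity and density, \eqref{square} holds on $\R^d$ with the vectors
$v_i^n-v_3^n$. Apply this to functions of $Lx$, cut off to a large ball in the
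directions of $\ker L$, and let the radius tend to infinity. The volume and
Jacobian factors cancel because $\sum1/p_j=1$.
\end{proof}

The left side of \eqref{square} is continuous in the vectors $u_i^n$, so the
estimate also holds for limits of such vectors.

\section{Proof of the Main Theorem, part (a)}

\begin{proposition}\label{turn}
Let $\vec\xi(\theta)$ be a smooth curve of smooth boundary points in a third
coordinate slice. Let $\vec v(\theta)$ be the unit inner normal, assume
$v_1\ne v_2$, and put $u_i=v_i-v_3$. Suppose that
$P(\theta)=\operatorname{span}(u_1,u_2)$ has constant dimension, and that
$u_1'(0)$ or $u_2'(0)$ lies outside $P(0)$. Then $\Lambda_D$ is not of type
$\vec p$, unless $p_1=2$ or $p_2=2$.
\end{proposition}

\begin{proof}
Suppose that $\Lambda_D$ is of type $\vec p$ with $p_1,p_2\ne2$. Choose
$\nu(0)\perp P(0)$ so that the numbers $a_i=-\nu(0)\cdot u_i'(0)$ are not both
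zero, and scale it so that each nonzero $a_i$ has $|a_i|\ge4$. Let $\nu(\theta)$
be the projection of $\nu(0)$ to $P(\theta)^\perp$. Differentiating
$\nu\cdot u_i=0$ gives $\nu'(0)\cdot u_i(0)=a_i$. In particular $\nu(0)$ and
$\nu'(0)$ are linearly independent. The surjections
\[
L_\delta x=\big(\nu'(0)\cdot x,\ -\delta^{-1}\nu(0)\cdot x\big)
\]
satisfy $L_\delta u_i(\delta\theta)\to a_i(1,\theta)$ as $\delta\to0$. Hence
\eqref{square} holds with the vectors $u_i^\omega=a_i(1,\theta_\omega)$, where
$\theta_\omega$ are the slopes of Lemma~\ref{strips}, with a constant
independent of $N$.

For $|a|\ge4$ let
$R_\omega^a=\bigcup_{1/2\le t\le1}\big(R_\omega+ta(1,\theta_\omega)\big)$. For
fixed $a$ these sets are pairwise disjoint, and their total area is $O(|a|)$.

If $a_1a_2\ne0$, take $f_i^\omega=\chi_{R_\omega^{a_i}}$ and $h=\chi_K$. The
left side of \eqref{square} is at least $1/4$ and the right side is
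$O(N^{-1/p_3})$, a contradiction.

By symmetry, the remaining case is $a_1\neq0=a_2$. Here we use the two
directions of Fefferman's argument, as in \cite{gl}. Put
$\varphi=\sum\chi_{R_\omega}$, so that $\int\varphi=1/2$. If $p_1<2$, take
\[
f_1^\omega=\chi_{R_\omega},\qquad f_2^\omega=\chi_{R_\omega^{-a_1}},\qquad
h=\sum_\omega f_2^\omega .
\]
We get $1\lesssim\|\varphi^{1/2}\|_{p_1}\le|K|^{1/p_1-1/2}$. If $p_1>2$, take
\[
f_1^\omega=\chi_{R_\omega^{a_1}},\qquad
f_2^\omega=\varphi^{p_1/(2p_2)-1/2}\chi_{R_\omega},\qquad
h=\varphi^{p_1/(2p_3)} .
\]
We get $\int\varphi^{p_1/2}\lesssim(\int\varphi^{p_1/2})^{1-1/p_1}$. Thus
$\int\varphi^{p_1/2}\lesssim1$, and H\"older's inequality gives
$1\lesssim|K|^{1-2/p_1}$. Both conclusions fail as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part \textup{(a)}]
Assume $j=3$. The Gauss map of the intersection with the slice has rank at least
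two on an open set. Pass to an open subset on which $\dim P$ is constant. At a
point of it, the normal $u_1-u_2$ and its tangential derivatives span a space of
dimension at least three. Since $\dim P\le2$, some tangential derivative of
$u_1$ or $u_2$ lies outside $P$. Proposition~\ref{turn} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{convex}\textup{(a)}]
The Gauss map of $\partial D$ is a local diffeomorphism near the given point. So
we may move to a nearby point where the normal is nondegenerate and the second
fundamental form is still definite. All three slices are transversal there, and
each intersection has $d-1\ge2$ nonzero principal curvatures. At most one
exponent equals $2$, so we can choose $j$ with $p_i\neq2$ for both $i\ne j$. For
a bounded smooth domain, use a boundary point farthest from the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cylinder}]
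Near the given point, the plane spanned by the triangle is a smooth function on
$\partial D$. By Proposition~\ref{turn} and symmetry, its derivative vanishes
along all three slices. These directions span the tangent space, so the plane is
constantly equal to $P$. All nearby normals then lie in $P^3$. Hence
$\partial D$ is locally invariant under translation by $\Gamma\cap(P^\perp)^3$.
\end{proof}

\section{Unboundedness on the border of and outside the local $L^2$ range}

In this section $d=2$. Both arguments test the form at many scales against a
single function concentrated near the origin.

\begin{proof}[Proof of Theorem \ref{mixed}]
Assume $(i,k,j)=(1,2,3)$. Parametrize the third slice curve by
$\theta\in[0,\theta_0]$, and let $u_l=v_l-v_3$ for the unit inner normal. Since
$X_2$ is a multiple of $(u_1^\perp,0,-u_1^\perp)$, the entry $\kappa_{32}$ is a
nonzero multiple of $u_1'\cdot u_1^\perp$. Thus $\kappa_{32}\ne0$ says that the
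direction of $u_1$ turns at nonzero speed. Likewise $\kappa_{31}\neq0$ says this
of $u_2$. We take $\theta_0$ so small that this persists on $[0,\theta_0]$.

Fix a large integer $B$. For $R\in\{B,B^2,\dots,B^N\}$ and $1\le n\le R$, use the
normal $R\vec v(n\theta_0/R)$ in Lemma~\ref{meyer}. Let $T_l^{R,n}$ be the
$1$-neighborhood of the segment $[\frac12,1]\,Ru_l(n\theta_0/R)$. For fixed $l$,
tubes with different $R$ are disjoint. Put
\[
A_l(R)=\Big\|\Big(\sum_n\chi_{T_l^{R,n}}\Big)^{1/2}\Big\|_{p_l}.
\]
If $u_l$ turns, the tubes have bounded overlap, and $A_l(R)\lesssim R^{2/p_l}$.
Whether or not it turns, Minkowski's inequality gives
$A_l(R)\lesssim R^{1/2+1/p_l}$ when $p_l\ge2$.

Take $h=\chi_{B(0,1)}$ and $f_l^{R,n}=\chi_{T_l^{R,n}}/A_l(R)$. If $\Lambda_D$
is of type $\vec p$, then \eqref{square} gives
\[
\sum_R\frac{R}{A_1(R)A_2(R)}\lesssim N^{1/p_1+1/p_2}=o(N).
\]
In case (a), each summand is $\gtrsim R^{2/p_3-1}\ge1$. In case (b) we have
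$p_3<2<p_2$, and each summand is $\gtrsim R^{1/p_3-1/p_1-1/2}\ge1$. In either
case we have a contradiction.
\end{proof}

Translation hypersurfaces have $\kappa_{jk}=0$ for $j\neq k$, so they need a
separate argument. By symmetry, the next proposition proves the last assertion
of the Main Theorem.

\begin{proposition}\label{endpoint}
In part \textup{(b)} of the Main Theorem, suppose that $\gamma_2$ and $\gamma_3$
have nonzero curvature at $0$. Then $\Lambda_D$ is not of type $\vec p$ when
$p_1\le2$.
\end{proposition}

\begin{proof}
Note that $p_2,p_3>2$. Fix a real nonzero $\phi\in C_c^\infty((1,2))$ with
$\int\phi=0$, and a bump function $\eta$ of integral one supported very near
$0$. Let $R$ run over $2^{m_0+1},\dots,2^{m_0+N}$, where $m_0$ is large and
fixed. Put
\[
\alpha(y)=\sum_RR^{3/2-2/p_2}\phi(Ry),\qquad
\beta(x)=\sum_RR^{3/2-2/p_3}\phi'(Rx),
\]
and define the Schwartz functions
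\begin{align*}
f_2(q)&=\iint e^{\ii q\cdot(\gamma_3(x)-\gamma_1(y))}\eta(x)\alpha(y)\,dx\,dy,\\
f_3(q)&=\iint e^{\ii q\cdot(\gamma_1(x)-\gamma_2(y))}\beta(x)\eta(y)\,dx\,dy.
\end{align*}
Fix $f_1$ with $\hat f_1=1$ on a large ball. Near the origin,
$D=\{\pm(y_1-x_1)>0\}$ in the coordinates \eqref{xy}. Therefore
\[
|\Lambda_D(f_1,f_2,f_3)|=c\Big|\iint_{\pm(y-x)>0}\alpha(y)\beta(x)\,dx\,dy\Big|
=c\|\phi\|_2^2\sum_RR^{2/p_1-1}\gtrsim N .
\]
Here terms with different values of $R$ contribute nothing, since they have mean
zero and are supported in disjoint intervals.

We claim that
\[
\Big|\int e^{\ii q\cdot\gamma_3(x)}\eta(x)\,dx\Big|\,
\Big|\int e^{-\ii q\cdot\gamma_1(y)}R\phi(Ry)\,dy\Big|
\lesssim\jap q^{-1/2}\min\Big(\frac{\jap q}R,\frac R{\jap q}\Big).
\]
The first factor is $O(\jap q^{-1/2})$ by van der Corput's lemma. The second is
$O(\min(1,|q|/R))$ because $\int\phi=0$. This settles $|q|\le R$. For $|q|>R$,
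one of $|q\cdot\gamma_1'|$ and $|q\cdot\gamma_3'|$ is $\gtrsim|q|$ throughout
$I$. Integration by parts then bounds the second factor by $CR/|q|$, or the
first by $C|q|^{-2}$. This proves the claim.

Since $|2/p_2-1/2|\le1/2$, the claim gives
\[
|f_2(q)|\lesssim\jap q^{-2/p_2}\sum_R
\min\Big(\frac{\jap q}R,\frac R{\jap q}\Big)^{1/2}.
\]
Hence $\|f_2\|_{p_2}\lesssim N^{1/p_2}$, and in the same way
$\|f_3\|_{p_3}\lesssim N^{1/p_3}$. Their product is $o(N)$.
\end{proof}

\section{A Bessel inequality}

We now prepare the positive result, in the setting of Section~\ref{coords}. The
parameter $s\ge1$ is the square of the spatial scale, and $q\in\R^2$ is the
position. Constants do not depend on $s$, $q$, the Schwartz functions $f_k$, or
small $\eps$.

Operators on $L^2(I)$ are identified with their kernels. We write $b\circ Z$ for
the pointwise product of a function $b(x,y)$ and a kernel $Z(x,y)$, and we put
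$\dot Z=\ii(x-y)\circ Z$. For $a\in\Z$, let $E_a$ be multiplication by
$e^{\ii ax}$.

\subsection{Windows}
Define
\[
\Op(r)(x,y)=\int_\R e^{\ii\sqrt s\,\zeta(x-y)}r(x,y,\zeta)\,d\zeta,\qquad
V=\Op(\jap\zeta^{-4}).
\]
Then $\langle Vu,u\rangle=\int|\hat u(\sqrt s\zeta)|^2\jap\zeta^{-4}d\zeta$.
Multiplying $\Op(r)$ by $\sqrt s(x-y)$ replaces $r$ by $\ii\partial_\zeta r$.
For self-adjoint $Z$, we write $Z=O(V)$ if $\pm Z\lesssim V$.

\begin{lemma}\label{symbols}
Let $\Op(r)$ be self-adjoint.

\textup{(a)} If $|\partial_{x,y}^\alpha r|\le B\jap\zeta^{-4}$ for
$|\alpha|\le8$, then $\Op(r)=O(BV)$.

\textup{(b)} Suppose that $r(x,y,\zeta)$ and $\sigma(x,\zeta)$ are smooth and,
with all their derivatives, rapidly decreasing in $\zeta$. If $\sigma$ is real
and $r(x,x,\zeta)=\sigma(x,\zeta)^2$, then $\Op(r)\ge-Cs^{-1/2}V$.
\end{lemma}

\begin{proof}
For (a), extend $r$ periodically in $x$ and $y$, and write
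$r=\sum r_{mn}(\zeta)e^{\ii(mx-ny)}$ with
$|r_{mn}|\lesssim B\jap m^{-4}\jap n^{-4}\jap\zeta^{-4}$. Then
\[
\langle\Op(r)u,u\rangle=\sum_{m,n}\int r_{mn}(\zeta)\,\hat u(\sqrt s\zeta+n)\,
\overline{\hat u(\sqrt s\zeta+m)}\,d\zeta .
\]
Apply Cauchy--Schwarz and
$\jap\zeta^{-4}\lesssim\jap n^4\jap{\zeta+n/\sqrt s}^{-4}$.

For (b), write $r=\sigma(x,\zeta)\sigma(y,\zeta)+(x-y)r_1$. The first term gives
a positive operator. The second gives $s^{-1/2}\Op(\ii\partial_\zeta r_1)$, to
which (a) applies.
\end{proof}

Let $\tau(x,y)$ be real and symmetric, with $\tau=c+O(\eps)$ in every $C^L(I^2)$
for some $c\in\{1,\frac32,2\}$. Put
\[
G_\tau=e^{-s\tau(x,y)(x-y)^2}=\Op\big((4\pi\tau)^{-1/2}e^{-\zeta^2/4\tau}\big),
\qquad w_\tau=G_\tau+C_0s^{-1/2}V .
\]
We call $w_\tau$ a \emph{window}. By Lemma~\ref{symbols}, we can fix $C_0$ so
that
\begin{equation}\label{W1}
s^{-1/2}V\le w_\tau\lesssim V,\qquad\sqrt s\,\dot w_\tau=O(V).
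\end{equation}
We need two further properties:
\begin{gather}
w_\tau\lesssim w_{\tau'}\quad\text{and}\quad
\pm\sqrt s\,\dot w_\tau\lesssim w_{\tau'}\qquad\text{if }\tau'\ge\tau+\tfrac14,
\label{W2}\\
E_a^*w_\tau E_a\lesssim\jap a^9w_\tau .\label{W3}
\end{gather}
For \eqref{W2}, take $C$ large. On the diagonal, the symbols of
$CG_{\tau'}-G_\tau$ and $CG_{\tau'}\pm\sqrt s\,\dot G_\tau$ equal the symbol of
$G_{\tau'}$ times a function that is at least $1$ and has bounded derivatives.
Apply Lemma~\ref{symbols}(b), and absorb all terms $O(s^{-1/2}V)$ using
\eqref{W1}. For \eqref{W3}, write
$E_a^*w_\tau E_a-w_\tau=b_a\circ\dot w_\tau$ with
$\|b_a\|_{C^8}\lesssim\jap a^9$. This is $O(\jap a^9s^{-1/2}V)$ by
Lemma~\ref{symbols}(a), and \eqref{W1} applies again.

For each $i$, let $g_i$ be the quadratic form on $\R^2$ determined by
\[
g_i(e_i)=1,\qquad g_i(e_l)=-2\quad(l\ne i).
\]
We use the following windows, each attached to one of the curves:
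\begin{itemize}
\item $w_i$, with $\tau=g_i(\bar\gamma_i)$, attached to $\gamma_i$;
\item $U_l$, with $\tau=3/2$, attached to $\gamma_l$;
\item $W_{il}$ for $l\neq i$, with $\tau=-g_i(\bar\gamma_l)$, attached to
$\gamma_l$.
\end{itemize}
From now on, every kernel attached to $\gamma_l$ is multiplied by
$e^{-\ii q\cdot(\gamma_l(x)-\gamma_l(y))}$, and $V_l$ denotes $V$ so modified.
This is a unitary conjugation commuting with $E_a$ and with $b\,\circ$. Thus
\eqref{W1}--\eqref{W3} persist, and in particular
\begin{equation}\label{order}
w_i\lesssim U_i,\qquad\pm\sqrt s\,\dot w_i\lesssim U_i,\qquad U_l\lesssim W_{il}.
\end{equation}

Write $g_i(\xi)=\sum g^{mn}\xi^m\xi^n$ with $g^{mn}=g^{nm}$, and put
$\partial_m=\partial/\partial q_m$ and $\Box=\sum g^{mn}\partial_m\partial_n$.
On a kernel $Z$ attached to $\gamma_l$,
\begin{equation}\label{deriv}
\partial_mZ=-\bar\gamma_l^m\circ\dot Z,\qquad
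\Box Z=-g_i(\bar\gamma_l)(x-y)^2\circ Z .
\end{equation}
So the Gaussian parts of $w_i$ and $W_{il}$ solve $\partial_sG=\Box G$ and
$\partial_sG=-\Box G$, respectively. By Lemma~\ref{symbols}(a), both
$\partial_s$ and $\Box$ send $s^{-1/2}V_l$ to $O(s^{-3/2}V_l)$. Hence
\begin{equation}\label{heat}
\partial_sw_i=\Box w_i+O(s^{-3/2}V_i),\qquad
\partial_sW_{il}=-\Box W_{il}+O(s^{-3/2}V_l).
\end{equation}

\subsection{The functions as operators}
Fix $\eta\in C_c^\infty((-1,1))$ with $\eta(0)=1$, and let $c_a=\jap a^{-3}$.
Let $\mathbf e_{ba}$ be the matrix units on $\ell^2(\Z)$. For $(i,j,k)$ cyclic,
define
\[
F^0_{ij}(x,y)=\eta(x)\eta(y)\hat f_k\big(\gamma_i(x)-\gamma_j(y)\big),\qquad
F_{ij}=\sum_{a,b\in\Z}c_ac_b\,E_aF^0_{ij}E_b\otimes\mathbf e_{ba},
\]
and put $F_{ji}=F_{ij}^*$. These are Hilbert--Schmidt operators on
$L^2(I)\otimes\ell^2(\Z)$. Operators on $L^2(I)$ act on this space through the
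first factor. Let $\cM$ be the uncentered Hardy--Littlewood maximal operator.

\begin{lemma}\label{mass}
The quantity $\mu_k(q,s)=\tr(V_iF_{ij}V_jF_{ij}^*)$ satisfies
$\mu_k(q,s)\lesssim\cM(|f_k|^2)(q')$ whenever $|q-q'|\le\sqrt s$.
\end{lemma}

\begin{proof}
Translating $f_k$, we may assume $q=0$. For a function $Z$ on $\R^2$ put
$\|Z\|_*^2=\int|\hat Z(z)|^2(1+|z|^2/s)^{-2}dz$. For a kernel on $I^2$, the
definition of $V$ gives $\tr(VZVZ^*)\le s^{-1}\|Z\|_*^2$. The norm
$\|\cdot\|_*$ is equivalent to the dual of the norm
$\|u\|_2+s^{-1/2}\|\nabla u\|_2+s^{-1}\|\nabla^2u\|_2$. By the chain rule and
duality, a smooth change of variables followed by a compactly supported cutoff
is bounded for $\|\cdot\|_*$, uniformly in $s\ge1$. Therefore
\[
\|E_aF^0_{ij}E_b\|_*\lesssim\jap a^2\jap b^2\|\hat f_k\|_* .
\]
Squaring and summing with the weights $c_a^2c_b^2$ gives
\[
\mu_k(0,s)\lesssim s^{-1}\int|f_k(z)|^2(1+|z|^2/s)^{-2}dz,
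\]
which implies the assertion.
\end{proof}

For bounded positive operators $Y$ and $w$, let $\cR(Y,w)=Y(1+wY)^{-1}$. This
equals $(Y^{-1}+w)^{-1}$ when $Y$ is invertible. It follows, by continuity in
the general case, that $0\le\cR\le Y$, that $\cR$ is increasing in $Y$, and that
it is decreasing in $w$. Moreover,
\begin{equation}\label{Rid}
\cR(cY,w/c)=c\,\cR(Y,w),\qquad\cR(BB^*,w)=B(1+B^*wB)^{-1}B^*.
\end{equation}
For a positive trace class operator $\cR$, put
$\|Z\|_\cR^2=\tr(\cR Z\cR Z^*)$. This is the square of a Hilbert seminorm, and
it is increasing in $\cR$. The modulated copies in $F_{ij}$ were included for
the sake of the next lemma.

\begin{lemma}\label{schur}
Let $\cR=\cR(Y,w)$, where $w$ is a window and $Y$ is a nonnegative linear
combination of operators $F_{il}WF_{il}^*$ with $W$ a window. Then
$\|b\circ Z\|_\cR\lesssim\|b\|_{C^{12}}\|Z\|_\cR$.
\end{lemma}

\begin{proof}
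Multiplying out the matrix units shows that $Y=\sum_ac_a^2E_aY_0E_a^*$ for some
$Y_0\ge0$. Thus $E_mYE_m^*\lesssim\jap m^6Y$. By \eqref{W3},
$E_mwE_m^*\gtrsim\jap m^{-9}w$. Monotonicity and \eqref{Rid} give
\[
E_m\cR E_m^*=\cR(E_mYE_m^*,E_mwE_m^*)\lesssim\jap m^9\cR .
\]
Hence $\|E_mZE_n\|_\cR\lesssim\jap m^{9/2}\jap n^{9/2}\|Z\|_\cR$. Now extend $b$
periodically and expand it in a Fourier series.
\end{proof}

\subsection{The determinant}
Fix $i$. For each of the two indices $l\ne i$, let $A_l$ be any positive
multiple of $F_{il}$. Put
\[
Y=\sum_{l\ne i}A_lW_{il}A_l^*,\qquad\cR=\cR(Y,w_i),\qquad
\mu=\sum_{l\neq i}\tr(V_iA_lV_lA_l^*).
\]
For a bounded open set $\Omega\subset\R^2$, let
$\widehat\Omega=\{(q,s):1\le s\le\operatorname{dist}(q,\Omega^c)^2\}$.

\begin{proposition}\label{bessel}
If $\eps$ is small enough, then
\[
\iint_{\widehat\Omega}\|\dot w_i\|_\cR^2\,dq\,ds
\lesssim\int_\Omega\sup_{s\ge1}\mu(q,s)\,dq .
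\]
The choice of $\eps$ and the constant depend only on the curves.
\end{proposition}

\begin{proof}
Write $w=w_i$ and $W=W_{ij}\oplus W_{ik}$, and let $A=[A_j\ A_k]$, so that
$Y=AWA^*$. Consider the Fredholm determinant
\[
L(w,W)=\log\det(1+wAWA^*)=\log\det(1+WA^*wA).
\]
It satisfies $0\le L\le\tr(wY)\lesssim\mu$. With $\cR'=\cR(A^*wA,W)$, its
derivatives in self-adjoint directions are
\begin{align*}
L_w[Z]&=\tr(\cR Z),& L_{ww}[Z,Z']&=-\tr(\cR Z\cR Z'),\\
L_W[Z]&=\tr(\cR'Z),& L_{WW}[Z,Z']&=-\tr(\cR'Z\cR'Z').
\end{align*}
Since $\cR\le Y$ and $\cR'\le A^*wA$, the first derivatives are $O(\mu)$ when
$Z=O(V_i)$ or $Z=O(V_j\oplus V_k)$, respectively.

Define a vector field in $q$ by
\[
J_m=\sum_ng^{mn}\big(L_w[\partial_nw]-L_W[\partial_nW]\big).
\]
By \eqref{deriv} and Lemma~\ref{symbols}(a), $|J|\lesssim s^{-1/2}\mu$. The
mixed second derivatives of $L$ contribute
\[
\sum_{m,n}g^{mn}\big(L_{wW}[\partial_nw,\partial_mW]
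-L_{wW}[\partial_mw,\partial_nW]\big)=0
\]
to $\dv J$. This cancellation is the reason for the opposite signs in
\eqref{heat}. Using \eqref{heat}, we obtain
\begin{multline}\label{identity}
\partial_sL-\dv J=\sum_{m,n}g^{mn}\tr(\cR\,\partial_mw\,\cR\,\partial_nw)\\
-\sum_{m,n}g^{mn}\tr(\cR'\partial_mW\,\cR'\partial_nW)+O(s^{-3/2}\mu).
\end{multline}
By \eqref{quotient}, \eqref{deriv} and Lemma~\ref{schur},
$\|\partial_mw+e_i^m\dot w\|_\cR\lesssim\eps\|\dot w\|_\cR$. So the first sum in
\eqref{identity} is $(1+O(\eps))\|\dot w\|_\cR^2$.

To control the second sum, repeat the construction with the single operator
$A_l$ in place of $A$. This gives $L_l$, $J_l$ and
$\cR_l'=\cR(A_l^*wA_l,W_{il})$. Lemma~\ref{schur} now applies to both sums in
\eqref{identity}. Since $g_i(e_i)=1$ and $g_i(e_l)=-2$, for small $\eps$ we get
\begin{equation}\label{edge}
\partial_sL_l-\dv J_l\ge\|\dot W_{il}\|^2_{\cR_l'}-Cs^{-3/2}\mu .
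\end{equation}
By \eqref{Rid}, the $l$-th diagonal block of $\cR'$ is
\[
A_l^*w^{1/2}(1+w^{1/2}Yw^{1/2})^{-1}w^{1/2}A_l .
\]
It is at most $\cR_l'$, because $Y\ge A_lW_{il}A_l^*$. The triangle inequality
and Lemma~\ref{schur} therefore give
\[
\|\partial_mW\|_{\cR'}\le\sum_l\|\partial_mW_{il}\|_{\cR'_l}
\lesssim\sum_l\|\dot W_{il}\|_{\cR_l'} .
\]
Thus the second sum in \eqref{identity} is
$O(\sum_l\|\dot W_{il}\|^2_{\cR_l'})$. Put $L^*=L+C_1\sum_lL_l$ and
$J^*=J+C_1\sum_lJ_l$, with $C_1$ large. Then \eqref{identity} and \eqref{edge}
yield
\begin{equation}\label{pointwise}
\tfrac12\|\dot w\|_\cR^2\le\partial_sL^*-\dv J^*+Cs^{-3/2}\mu,
\end{equation}
where $0\le L^*\lesssim\mu$ and $|J^*|\lesssim s^{-1/2}\mu$.

Finally, let $\delta(q)=\operatorname{dist}(q,\Omega^c)$. Choose a nondecreasing
Lipschitz function $\psi$ that is $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$,
and put $\theta(q,s)=\psi(\delta(q)/\sqrt s)$. This function has compact support
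in $\Omega\times[1,\infty)$, equals $1$ on $\widehat\Omega$, and satisfies
\[
|\partial_s\theta|+s^{-1/2}|\nabla_q\theta|
\lesssim s^{-1}\chi_{\{\delta^2\le s\le4\delta^2\}}.
\]
Multiply \eqref{pointwise} by $\theta$ and integrate by parts. The boundary term
at $s=1$ is nonpositive. For each $q\in\Omega$, the remaining terms have
$s$-integral $O(\sup_s\mu)$.
\end{proof}

\section{Proof of the Main Theorem, part (b)}

By Proposition~\ref{endpoint}, only boundedness remains to be proved. Fix $\eps$
as in Proposition~\ref{bessel}, let $p_1,p_2,p_3>2$, and normalize
$\|f_k\|_{p_k}=1$. The function
\[
\mathfrak M=\sum_k\cM(|f_k|^2)^{p_k/2}
\]
satisfies $\int\mathfrak M\lesssim1$. Put $H_i=\sqrt s\,\dot w_i$ and
\[
\Theta(q,s)=\tr(H_1F_{12}H_2F_{23}H_3F_{31}).
\]
We first prove that
\begin{equation}\label{goal}
\int_1^\infty\!\!\int_{\R^2}|\Theta(q,s)|\,dq\,\frac{ds}s\lesssim1,
\end{equation}
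and then recover the multiplier from $\Theta$.

\subsection{Products at one vertex}
By \eqref{order}, $H_i=U_i^{1/2}M_iU_i^{1/2}$ with $M_i$ self-adjoint and
$\|M_i\|\lesssim1$. Put $T_{ij}=U_i^{1/2}F_{ij}U_j^{1/2}$, so that
$T_{ji}=T_{ij}^*$ and
\[
\Theta=\tr(M_1T_{12}M_2T_{23}M_3T_{31}).
\]
For $\lambda\in2^\Z$ and $\{i,j,k\}=\{1,2,3\}$, let $Q_{ij}^\lambda$ be the
spectral projection of $T_{ij}^*T_{ij}$ for the interval $[0,\lambda^{2/p_k}]$.
Let $\cR_{i,\lambda}$ be the operator $\cR$ of Proposition~\ref{bessel} for the
choice $A_j=\lambda^{-1/p_k}F_{ij}$ and $A_k=\lambda^{-1/p_j}F_{ik}$. Put
\[
d_i^\lambda=s\|\dot w_i\|^2_{\cR_{i,\lambda}}=\|H_i\|^2_{\cR_{i,\lambda}}.
\]
We claim that
\begin{equation}\label{vertex}
\|Q_{ij}^\lambda T_{ij}^*M_iT_{ik}Q_{ik}^\lambda\|_\HS
\lesssim\lambda^{1/p_j+1/p_k}(d_i^\lambda)^{1/2}.
\end{equation}
Indeed, let $B_l=A_lU_l^{1/2}$. By \eqref{order}, monotonicity and \eqref{Rid},
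\[
\cR_{i,\lambda}\gtrsim\cR(B_lB_l^*,U_i)=B_l(1+B_l^*U_iB_l)^{-1}B_l^*
\ge\tfrac12B_lQ_{il}^\lambda B_l^* .
\]
Use this with $l=j$ for one copy of $\cR_{i,\lambda}$ in $d_i^\lambda$, and with
$l=k$ for the other. The result is
$d_i^\lambda\gtrsim\|Q_{ij}^\lambda B_j^*H_iB_kQ_{ik}^\lambda\|_\HS^2$, which is
\eqref{vertex}.

\subsection{Summing over singular values}
Let $T_{ij}^\lambda=T_{ij}Q_{ij}^\lambda=Q_{ji}^\lambda T_{ij}$. This is the
part of $T_{ij}$ with singular values at most $\lambda^{1/p_k}$. Let
$\Theta^\lambda$ be the trace obtained by using $T_{ij}^\lambda$ in place of
$T_{ij}$. It equals $\Theta$ for large $\lambda$ and tends to $0$ as
$\lambda\to0$. The difference $\Theta^\lambda-\Theta^{\lambda/2}$ is a sum of
three terms, which up to cyclic permutation have the form
\[
\tr\big(M_1T_{12}^{\lambda'}M_2\,\Delta\,M_3T_{31}^{\lambda''}\big),\qquad
\Delta=T_{23}^\lambda-T_{23}^{\lambda/2},\quad\lambda',\lambda''\le\lambda .
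\]
The nonzero singular values of $\Delta$ exceed $(\lambda/2)^{1/p_1}$. So
$\Delta=\Delta\Delta^+\Delta$, where the pseudoinverse satisfies
$\|\Delta^+\|\le2\lambda^{-1/p_1}$. By \eqref{vertex}, the displayed trace is at
most
\[
C\lambda^{-1/p_1}\|T_{12}^{\lambda'}M_2\Delta\|_\HS\,
\|\Delta M_3T_{31}^{\lambda''}\|_\HS
\lesssim\lambda\,(d_2^\lambda d_3^\lambda)^{1/2}.
\]

This term vanishes unless $\|T_{23}\|^{p_1}>\lambda/2$. Since
$\|T_{23}\|^2\lesssim\mu_1$, Lemma~\ref{mass} then gives
$(q,s)\in\widehat{\Omega_\lambda}$, where
$\Omega_\lambda=\{\mathfrak M>c\lambda\}$ for a small fixed $c$. The sets
$\Omega_\lambda$ are open and bounded. We have shown that
\[
|\Theta|\lesssim\sum_{\lambda\in2^\Z}\lambda\,\chi_{\widehat{\Omega_\lambda}}
\sum_id_i^\lambda .
\]
By Proposition~\ref{bessel} and Lemma~\ref{mass}, the left side of \eqref{goal}
is therefore at most a constant times
\[
\sum_k\sum_\lambda\lambda^{1-2/p_k}\int_{\Omega_\lambda}\cM(|f_k|^2)
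\lesssim\sum_k\int\mathfrak M^{1-2/p_k}\cM(|f_k|^2)\lesssim\int\mathfrak M .
\]
The geometric series converge because $p_k>2$. This proves \eqref{goal}.

\subsection{Recovering the multiplier}
Define $\Theta^G$ like $\Theta$, but using only the Gaussian part of each $w_i$.
This changes $H_i$ by $O(s^{-1/2}V_i)$. An operator that is $O(V_i)$ has the
form $V_i^{1/2}MV_i^{1/2}$ with $\|M\|\lesssim1$. Hence
\[
|\Theta^G|+\sqrt s\,|\Theta-\Theta^G|\lesssim(\mu_1\mu_2\mu_3)^{1/2}
\lesssim\mathfrak M(q).
\]
In particular, \eqref{goal} holds for $\Theta^G$.

Write out $\Theta^G$ as an integral, with the kernels of $F_{ij}$ evaluated at
$(x_i,y_j)$. The trace over $\ell^2(\Z)$ produces the factor
\[
\varpi(x_1+y_3)\,\varpi(x_2+y_1)\,\varpi(x_3+y_2),\qquad
\varpi(t)=\sum_ac_a^2e^{\ii at}.
\]
Here $\varpi\in C^4$ and $\varpi(0)>0$. After the change of variables
\eqref{xy},
\[
\Theta^G(q,s)=\int_{\R^6}e^{\ii q\cdot(\xi_1+\xi_2+\xi_3)}m_s(\vec\xi\,)
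\prod_k\hat f_k(\xi_k)\,d\vec\xi,\qquad
m_s=\beta\,s^{3/2}a_1a_2a_3\,e^{-sh}.
\]
In this formula $h=\sum_ig_i(\bar\gamma_i)a_i^2$, and $\beta\in C_c^4$ is
independent of $s$, with $\beta(0)\ne0$. Fourier inversion gives
$\int\Theta^G\,dq=(2\pi)^2\Lambda_{m_s}(f_1,f_2,f_3)$.

By \eqref{aj}, on $\Gamma$ we have $h=a_1^2h_0$ with $h_0$ smooth and positive.
Thus $\int_1^\infty|m_s|\,ds/s$ is bounded there, and \eqref{goal} shows that
$m=\int_1^\infty m_s\,ds/s$ gives a form of type $\vec p$. Explicitly, off
$\Sigma$,
\[
m=\beta a_1a_2a_3\Big(\frac{\sqrt\pi}2h^{-3/2}-\int_0^1s^{1/2}e^{-sh}\,ds\Big)
=\beta_1\sgn(a_1)+\beta_2,
\]
where $\beta_1,\beta_2\in C_c^4(\Gamma)$ and $\beta_1(0)\ne0$.

Choose $\psi\in C_c^\infty(\Gamma)$ equal to $1$ near $0$ and supported where
$\beta_1\neq0$. Then $\psi\sgn(a_1)=(\psi/\beta_1)(m-\beta_2)$ gives a form of
type $\vec p$. For small $r$, the symbol $\chi_D$ is
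$\psi\,(1\pm\sgn a_1)/2$ times the characteristic function of the box. So
$\Lambda_D$ is of type $\vec p$, and the Main Theorem is proved.\qed

\begin{proof}[Proof of Corollary \ref{convex}\textup{(b)}]
Take pairwise independent vectors $e_1,e_2,e_3$ with sum zero, and let
$\gamma_j(x)=xe_j+x^2e_j^\perp$, where $\perp$ is rotation by $\pi/2$. Define
$\vec v\in\Gamma$ by
\[
v_3-v_2=e_1^\perp,\qquad v_1-v_3=e_2^\perp,\qquad v_2-v_1=e_3^\perp .
\]
On $\Sigma$ we have
$\vec v\cdot\vec\xi=\sum\gamma_j(x_j)\cdot e_j^\perp=\sum|e_j|^2x_j^2$. So
$\vec v$ is normal at the origin, and the second fundamental form is definite
there. For small $r$, one of the two domains in the Main Theorem is convex. All
three curves have nonzero curvature, so this domain has the required range.
\end{proof}

\section{Open directions and remarks}\label{open}

\subsection{Open directions}
All of these concern $d=2$.

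\subsubsection*{General boundaries}
We do not know whether every smooth hypersurface is locally bounded in the open
local $L^2$ range near a point with nondegenerate normal. Our proof needs the
three Hilbert spaces supplied by the curves $\gamma_j$, and we have no
substitute for them when some $\kappa_{jk}$ with $j\ne k$ is nonzero.

\subsubsection*{Closed smooth boundaries}
The convex domain in Corollary~\ref{convex}(b) has flat faces as well as a
curved one. The boundary of a bounded smooth domain always has degenerate
normals. We do not know whether such a domain can be of some type $\vec p$. By
\cite{gl}, the ball is not.

\subsubsection*{Remaining exponents}
Suppose that only $\gamma_3$ is curved. The Main Theorem gives boundedness when
all $p_j>2$, and Gautam's theorem excludes $p_1<2$ and $p_2<2$. The other
triples are not decided here. For a general positively curved boundary, we have
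excluded $p_j=2$ only under the hypotheses of Theorem~\ref{mixed}(a) or
Proposition~\ref{endpoint}.

\subsection{Remarks}
\begin{enumerate}
\item The case $a_1a_2\neq0$ in the proof of Proposition~\ref{turn} needs no
restriction on $\vec p$, and it is valid for $d=2$. For the ball
$\{|\xi_1|^2+|\xi_2|^2<1\}$, the slice $\xi_3=0$ has $u_2=-u_1$. This recovers
the unboundedness theorem of \cite{gl} in the open Banach triangle.
\item Taking the three curves to be lines and letting the box expand, part (b)
of the Main Theorem recovers the bounds of \cite{openai,llww} for the
triangular Hilbert transform in the open local $L^2$ range, without maximal
truncations.
\end{enumerate}

\end{document}
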